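\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,url}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sharp relaxation times and fluctuation bounds for PDMP sampling of densities with hard constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:}
Samplers built from piecewise-deterministic Markov processes can target densities with discontinuities. Their speed is hard to determine when the discontinuities are all that confines the target, because the usual criteria rely on the Hessian of the log-density, which is then zero. We determine it for lattice fields on a torus of side $L$ that are subject only to local linear inequalities. Under natural rigidity conditions, we prove that the covariance of the uniform distribution is comparable, uniformly in $L$, to that of the Gaussian field in which every constraint is replaced by a spring, and that its Poincar\'e constant is of order $L^2$. The Bouncy Particle Sampler with specular reflection then relaxes in time of order $L$. No other boundary kernel improves this order, and reversible single-site samplers need at least order $L^2$ sweeps. The covariance bound shows that a uniformly random Lipschitz function has bounded variance in dimensions three and higher, which answers the periodic form of a question of Brascamp, Lieb and Lebowitz from 1975. It also shows that the face-centred cubic hard-sphere crystal has bounded positional fluctuations in the close-packing limit.

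{\bf Keywords:} Bouncy particle sampler; Brascamp--Lieb inequality; Hammock potential; Hard spheres; Non-reversible samplers; Restricted domains.

\section{Introduction}

Piecewise-deterministic Markov processes (PDMPs) underlie a family of non-reversible Monte Carlo algorithms, which includes the Bouncy Particle Sampler (BPS) \cite{BVD}, the Zig-Zag Process \cite{BFR} and the Coordinate Sampler \cite{WR}. Bierkens et al.\ \cite{restricted} adapted them to restricted domains. Chevallier, Power, Wang and Fearnhead \cite{CPWF} treated general piecewise-smooth densities, and gave a condition on the boundary kernel under which the target is invariant. In their experiments the choice of kernel mattered a great deal, and the BPS with specular reflection appeared to avoid diffusive behaviour. Their theory does not say how fast any of these samplers converges.

Rates are now available for many log-concave targets \cite{ADNR,LW,MW}. The closest result to ours is that of Eberle and L\"orler \cite{EL}: on a smooth convex domain the specular BPS relaxes in time of order $\sqrt{C_P}$, where $C_P$ is the Poincar\'e constant of the target. To use such a result one has to know $C_P$. For a smooth density it can be bounded through the Hessian of the log-density, by the Brascamp--Lieb inequality \cite{BL}. For the uniform distribution on a polytope that Hessian vanishes. Progress on the Kannan--Lov\'asz--Simonovits conjecture \cite{Klartag} bounds $C_P$ in terms of the covariance of the target, but gives no bound on the covariance.

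Estimating this covariance is an old problem, as two examples show. The first is the uniform distribution on functions on a lattice whose values at neighbouring sites differ by at most one, known as the hammock model. Brascamp, Lieb and Lebowitz \cite{BLL} asked whether it fluctuates like the Gaussian free field, and in particular whether its variance stays bounded in dimension three and higher. Mi{\l}o\'s and Peled \cite{MiP} proved the logarithmic lower bound in dimension two. Upper bounds have been obtained for several classes of potentials that are not uniformly convex \cite{MaP,Dario,Sellke}, but these classes do not contain the hammock model, and we know of no earlier upper bound of the right order for it on the cubic lattice. The second example is a crystal of hard spheres near close packing, whose configuration space is a polytope \cite{SW} and a natural target for event-chain algorithms \cite{KK}. Here it is common in physics to replace each pair of colliding spheres by an effective spring \cite{BW}.

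We prove that replacing constraints by springs gives the correct covariance, up to constant factors, for a class of models that contains both examples in every dimension considered. We also show that $C_P$ is of order $L^2$, with no logarithmic loss. This identifies the relaxation time of the specular BPS as being of order $L$, and proves that on these targets it is optimal among the samplers and kernels of \cite{CPWF} and faster by a factor $L$ than any reversible single-site sampler.

The proof is based on the boundary condition of the sampler. A function $\ip{v}{w(\phi)}$ of position $\phi$ and velocity $v$ is unchanged by reflections exactly when the vector field $w$ is tangent to the boundary. We show that a tangent field that varies slowly with $\phi$ must nearly satisfy every one of these tangency conditions throughout the polytope. Several ingredients come from earlier work. The reduction of a variance bound to an inequality for vector fields is the method of Helffer and Sj\"ostrand \cite{HS}. Using the derivative of the field to compensate for missing convexity goes back to Helffer \cite{Helffer}, and Dario \cite{Dario} uses a dynamical form of this idea. Arguing through a percolating set of stiff bonds follows Magazinov and Peled \cite{MaP}. What we add is a proof that hard constraints are locally stiff on such a set, and a way to control the remaining holes at polynomial cost. We use neither monotonicity nor reflection positivity, which allows us to treat vector-valued fields.

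Section~\ref{sec:setting} describes the models and states the main result. Section~\ref{sec:slack} gives basic estimates on the constraints, and Section~\ref{sec:active} proves the inequality for tangent fields. We deduce the bounds on the covariance and on $C_P$ in Section~\ref{sec:cov}, compare samplers in Section~\ref{sec:compare}, and close with a discussion. Three shorter arguments are left to the appendices.

\section{Densities with hard constraints}\label{sec:setting}

\subsection{General construction}

Fix $d\ge2$, $m\ge1$ and a finite list of pairs $(a_j,b_j)$, $j\in J$, of non-zero vectors $a_j\in\R^m$ and $b_j\in\Z^d$. A \emph{field} is a map $\phi$ from $\Z^d$, or from the torus $\T=(\Z/L\Z)^d$, to $\R^m$. A \emph{bond} is a pair $e=(x,j)$. It is based at $x$ and has ends $x$ and $x+b_j$. Its \emph{strain} and \emph{slack} are
\[
D_e\phi=\ip{a_j}{\phi(x+b_j)-\phi(x)},\qquad s_e(\phi)=1-D_e\phi .
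\]
Let $\X$ be the Euclidean space of fields on $\T$ with sum zero, and let $n=m(L^d-1)$ be its dimension. We identify fields that differ by a constant. Our target $\pi$ is the uniform distribution on
\[
K=\{\phi\in\X: s_e(\phi)\ge0\text{ for every bond }e\},
\]
and $\P$, $\E$ and $\Var$ refer to $\pi$. The network of springs that corresponds to $K$ is the operator $H$ on $\X$ given by
\[
\ip{u}{Hu}=\sum_e(D_eu)^2 .
\]
The symbol $\nabla$ always denotes differentiation with respect to $\phi$. The Poincar\'e constant $C_P$ is the least number such that $\Var F\le C_P\,\E|\nabla F|^2$ for all smooth $F$.

Distances between sites are measured in the maximum norm. We write $Q_r(x)$ for the cube of radius $r$ about $x$, and $Q_r=Q_r(0)$. A bond is \emph{inside} a set if both its ends are in the set, and \emph{meets} it if at least one end is. A \emph{rigid motion} is an affine field on $\Z^d$ all of whose strains vanish.

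\begin{assumption}\label{ass}
\begin{enumerate}[label=(\roman*)]
\item \emph{Rigidity.} There is $r\ge2+\max_j|b_j|$ such that any field whose strains vanish inside $Q_r$ agrees on $Q_2$ with a rigid motion.
\item \emph{No constraint is redundant.} For all $0<\epsilon<M$ there are $r'$ and $\kappa>0$ with the following property. Suppose that $e$ is based at $0$ and that $\epsilon\le s_f(\phi)\le M$ for all bonds $f$ meeting $Q_{r'}$. Then $\phi$ can be altered in $Q_{r'}$ so that $s_e\le-\kappa$, and $s_f\ge0$ for all other such bonds.
\item Either the slacks are bounded on $K$, uniformly in $L$, or the linear isometries of $K$ permute the bonds transitively.
\end{enumerate}
\end{assumption}

From now on $L$ is sufficiently large. The letters $c$ and $C$ denote positive constants that depend only on the list $(a_j,b_j)$ and may change from line to line. We write $A\asymp B$ for $cB\le A\le CB$.

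\subsection{Two examples}

\begin{enumerate}
\item The \emph{hammock model} has $m=1$ and the constraints $|\phi(x)-\phi(y)|\le1$ for all nearest neighbours $x,y$. Each edge of $\T$ carries two bonds.
\item For the \emph{close-packed crystal}, let $m=d\in\{2,3\}$, and use a basis to identify $\Z^d$ with the triangular or face-centred cubic lattice of spacing one. Place a sphere of diameter $1-\delta$ at each point $x+\delta\phi(x)$. As $\delta\to0$, the condition that no two spheres overlap becomes
\[
-\ip{\beta}{\phi(x+\beta)-\phi(x)}\le1\quad\text{for all nearest-neighbour vectors }\beta .
\]
There is one bond for each pair of neighbours, and $K$ is the polytope of Salsburg and Wood \cite{SW}.
\end{enumerate}
Both satisfy Assumption~\ref{ass}; see Appendix~\ref{app:examples}.

\subsection{The sampler and the main result}

The BPS for $\pi$ has a velocity $v\in\X$, which is redrawn from the standard Gaussian law $\mathcal N$ at the times of a Poisson process of rate $\gamma$. In between, the position moves with velocity $v$ and is reflected specularly at $\partial K$. This reflection is the limiting kernel derived in \cite{CPWF}. We write $P_t$ for the semigroup, and $\|\cdot\|$ for the norm of $L^2(\pi\otimes\mathcal N)$.

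\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass} the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\Var\ip{u}{\phi}\asymp\ip{u}{H^{-1}u}$ for all $u\in\X$.
\item $C_P\asymp L^2$.
\item If $\gamma=1/L$, then $\|P_tF\|\le Ce^{-ct/L}\|F\|$ for all $t\ge0$ and all $F$ with mean zero.
\end{enumerate}
\end{theorem}

Proposition~\ref{prop:lower} shows that the rate in (iii) is optimal. By Lemma~\ref{lem:korn} below, $H$ is comparable to the discrete Laplacian, acting on each of the $m$ components. Part (i) and the standard estimates for the Green function of the torus therefore give the following.

\begin{corollary}
For the hammock model and for the close-packed crystal, and for all sites $x\neq0$,
\[
\E|\phi(x)-\phi(0)|^2\asymp
\begin{cases}\log(1+|x|)&d=2,\\ 1&d\ge3.\end{cases}
\]
\end{corollary}

\subsection{Review: analysis on convex bodies}

We use the following known results.
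\begin{enumerate}[label=(F\arabic*)]
\item\label{F:neumann} If $F$ is square-integrable on a convex body, the Neumann problem $-\Delta\psi=F-\E F$ has a solution in $H^2$, and $\E|\nabla^2\psi|^2\le\Var F$, with the Hilbert--Schmidt norm on the left \cite[Sections 3.1 and 3.2]{Grisvard}.
\item\label{F:pw} The Poincar\'e constant of a convex body is at most its squared diameter \cite{PW}.
\item\label{F:milman} The Poincar\'e constant of a convex body is at most a universal constant times the supremum of $\Var F$ over $1$-Lipschitz functions $F$ \cite{Milman}.
\item\label{F:entropy} A log-concave probability density on $\R^k$ with differential entropy $h$ is bounded by $e^{k-h}$ \cite{BM}.
\item\label{F:kesten} Call two points of $\Z^d$ \emph{$*$-adjacent} if their distance is one, and let $\mathcal C\subset\Z^d$ be finite and $*$-connected. Consider the points that are $*$-adjacent to $\mathcal C$ and are joined to infinity by a nearest-neighbour path avoiding $\mathcal C$. For $d\ge2$ these points form a connected set \cite[Lemma 2.23]{Kesten}, \cite{Timar}.
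\end{enumerate}

We call $w\in H^1(K;\X)$ a \emph{tangent field} if, for every bond $e$, the trace of $D_ew$ on the face $\{s_e=0\}$ is zero. We write $|\nabla w|^2=\sum_y|\nabla w(y)|^2$. Taking $w=\nabla\psi$ in \ref{F:neumann} shows that every $F\in H^1(K)$ has a tangent field with
\begin{equation}\label{eq:HS}
\Var F=\E\ip{\nabla F}{w},\qquad \E|\nabla w|^2\le\Var F .
\end{equation}

\section{Basic properties of the constraints}\label{sec:slack}

\subsection{Rigidity}

\begin{lemma}\label{lem:korn}
\begin{enumerate}[label=(\roman*)]
\item Let $S\subset\Z^d$ be finite and $*$-connected. If $|D_e\phi|\le\theta$ for all bonds within distance $r$ of $S$, there is a rigid motion $R$ with $|\phi-R|\le C|S|^2\theta$ on $S$.
\item For $k\in[-\pi,\pi]^d$ and $\xi\in\mathbb C^m$,
\[
\sum_j|\ip{a_j}{\xi}|^2\,|e^{i\ip{k}{b_j}}-1|^2\asymp|k|^2|\xi|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
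(i) The distance from $\phi|_{Q_2}$ to the rigid motions is a seminorm on the finite-dimensional space of fields on $Q_r$, and it vanishes when the strains inside $Q_r$ do. Hence each $x\in S$ has a rigid motion $R_x$ with $|\phi-R_x|\le C\theta$ on $Q_2(x)$. If $x$ and $y$ are $*$-adjacent, the affine map $R_x-R_y$ is at most $C\theta$ on $Q_1(x)$, and so at most $C|S|\theta$ on $S$. Summing along paths in $S$ proves the claim.

(ii) The upper bound is clear, and for the lower bound we may take $\xi$ real. If the sum vanished for some non-zero $k$ and $\xi$, the field $\xi\cos\ip{k}{x}$ would have zero strains without being affine, contrary to (i). It follows that $\sum_j\ip{a_j}{\xi}^2\ip{k}{b_j}^2$, which is the leading term as $k\to0$, is also positive for non-zero $k$ and $\xi$. The bound follows by compactness.
\end{proof}

\subsection{Conditional polytopes}

Let $\Lambda\subset\T$ be a cube of side $\ell\le L/2$. Let $\F_\Lambda$ be generated by the differences of $\phi$ outside $\Lambda$, and write $\E_\Lambda=\E[\,\cdot\,|\F_\Lambda]$. Given $\F_\Lambda$, the values of $\phi$ in $\Lambda$ are uniform on a polytope $K_\Lambda$ of dimension $n_\Lambda=m|\Lambda|$. We also allow $\Lambda=\T$, with $K_\T=K$ and $n_\T=n$.

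The strains of each type $j$ sum to zero over $\T$. Hence $\E s_e=1$, and the total slack of the bonds that meet $\Lambda$ is constant on $K_\Lambda$. By Lemma~\ref{lem:korn}(ii) and the discrete Poincar\'e inequality, the difference $u$ of two points of $K_\Lambda$ satisfies $|u|^2\le C\ell^2\sum_e(D_eu)^2$. Therefore
\begin{equation}\label{eq:diam}
\diam K_\Lambda\le C\ell\sum_{e\text{ meets }\Lambda}s_e,\qquad \diam K\le CL^{d+1}.
\end{equation}

For a bond $e$ inside $\Lambda$ we define its \emph{pressure}
\[
p_e^\Lambda=\lim_{\eta\downarrow0}\eta^{-1}\,\P(s_e\le\eta\,|\,\F_\Lambda),\qquad p_e=p_e^\T .
\]
This is the area of the face $\{s_e=0\}$ of $K_\Lambda$, divided by $|\nabla s_e|$ and by the volume of $K_\Lambda$. It is proportional to the rate at which a stationary BPS in $K_\Lambda$ hits that face. By Fatou's lemma,
\begin{equation}\label{eq:tower}
p_e^\Lambda\ge\E_\Lambda\, p_e^{\Lambda'}\qquad\text{if $e$ is inside $\Lambda'\subset\Lambda$.}
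\end{equation}

The next lemma says that a face with positive pressure acts like a spring on the average of a tangent field.

\begin{lemma}\label{lem:wall}
Let $e$ be inside $\Lambda$. Then $p_e^\Lambda\,\E_\Lambda s_e\le n_\Lambda$, and for every tangent field $w$, almost surely,
\[
p_e^\Lambda\,(\E_\Lambda s_e)\,(\E_\Lambda D_ew)^2\le(n_\Lambda+2)(\diam K_\Lambda)^2\,\E_\Lambda|\nabla D_ew|^2 .
\]
Moreover $\sum_ep_e=n$, and so $p_e\le m$.
\end{lemma}

\begin{proof}
Let $\bar\phi$ be the barycentre of $K_\Lambda$ and $\nu$ its outer normal. For $G\in H^1(K_\Lambda)$ the divergence theorem gives
\[
\frac1{|K_\Lambda|}\int_{\partial K_\Lambda}G^2\ip{\phi-\bar\phi}{\nu}
=\E_\Lambda\big[n_\Lambda G^2+2G\ip{\nabla G}{\phi-\bar\phi}\big].
\]
The integrand on the left is non-negative. If $G$ is constant on the face $\{s_e=0\}$, that face contributes $G^2p_e^\Lambda\E_\Lambda s_e$. Taking $G=1$ proves the first claim.

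Approximating $w$ by smooth fields and using Fubini's theorem shows that, almost surely, $D_ew$ belongs to $H^1(K_\Lambda)$ and vanishes on the face. We take $G=D_ew-\E_\Lambda D_ew$ and bound the right-hand side by \ref{F:pw}.

Finally, Assumption~\ref{ass}(ii) implies that different bonds give different faces of $K$. So $G=1$ and $\Lambda=\T$ give $\sum_ep_e=n$, and translation invariance gives $p_e\le m$.
\end{proof}

\subsection{Small and large slacks}

\begin{lemma}\label{lem:tails}
For every set $A$ of bonds and every $\eta>0$,
\begin{enumerate}[label=(\roman*)]
\item $\P(s_e\le\eta\text{ for all }e\in A)\le(C\eta)^{c|A|}$;
\item $\E\exp\big(c\sum_{e\in A}s_e\big)\le2^{|A|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $A'\subset A$ with $|A'|\ge c|A|$ in which no two bonds share an end. For $e=(x,j)\in A'$, let $u_e$ be the field that equals $a_j/|a_j|^2$ at $x$ and is zero elsewhere. Moving along $u_e$ changes $s_e$ at unit rate and leaves the other slacks in $A'$ fixed. Given the line through $\phi$ in this direction, $s_e$ is uniform on an interval, whose length we call $\lambda_e$. Cauchy's formula for the projection of $K$ along $u_e$ gives
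\[
\E\lambda_e^{-1}=\sum_fp_f\,(D_fu_e)_+\le C .
\]
Conditioning decreases entropy. So the chain rule and Jensen's inequality show that the vector $(s_e)_{e\in A'}$ has entropy at least $\sum_{e\in A'}\E\log\lambda_e\ge-C|A'|$. This vector is log-concave, being an affine image of $\pi$. By \ref{F:entropy} its density is at most $C^{|A'|}$, which proves (i).

(ii) This is immediate if the slacks are bounded. In the transitive case, Lemma~\ref{lem:wall} shows that all the pressures equal $p=n/(|J|L^d)\ge c$. Fix numbers $t_e\ge0$. By the Brunn--Minkowski inequality, the function $\tau\mapsto\log\P(s_e\ge\tau t_e\text{ for all }e)$ is concave on $[0,\infty)$. It vanishes at $0$, where its derivative is $-p\sum_et_e$. Thus
\[
\P(s_e\ge t_e\text{ for all }e)\le\exp\Big(-p\sum_et_e\Big).
\]
Now write $e^{ps/2}=1+\int_0^\infty\frac p2e^{pt/2}1_{s\ge t}\,dt$ and expand the product over $A$. Each of the $2^{|A|}$ terms has expectation at most one.
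\end{proof}

\section{Active boundaries and tangent fields}\label{sec:active}

Lemma~\ref{lem:wall} gives no information about a bond whose pressure is zero, and this occurs whenever other constraints prevent the bond from becoming tight. We first show that such bonds are confined to small clusters of blocks.

\subsection{Stiff blocks}

Tile $\Z^d$ by cubes of side $\rho\ge r$, called \emph{blocks}. We only use blocks that lie in one cube of side $L/2$, so we may regard them as subsets of $\T$. Let $B^+$ be the set of sites within distance $3\rho$ of the block $B$. Given $p_*>0$, we call $B$ \emph{stiff} if $p_e^{B^+}\ge p_*$ for every bond $e$ with an end within distance $\rho$ of $B$.

\begin{proposition}\label{prop:stiff}
For every $\alpha>0$ there are $\rho$ and $p_*$, independent of $L$, such that any $k$ distinct blocks all fail to be stiff with probability at most $\alpha^k$.
\end{proposition}

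\begin{proof}
In this proof $c$ and $C$ do not depend on $\rho$. If the average slack over a set $A$ of bonds is below $\epsilon$, then half of these slacks are below $2\epsilon$. So by Lemma~\ref{lem:tails} we can fix $\epsilon<1<M$ such that this average is below $\epsilon$ with probability at most $e^{-|A|}$, and above $M$ with probability at most $e^{-|A|}$.

Put $t=\lceil\log^2\rho\rceil$ and $\eta=\rho^{-C_1}$, with $C_1$ to be chosen. Let $\tilde\phi(y)$ be the average of $\phi$ over $Q_t(y)$. Then $s_f(\tilde\phi)$ is the average slack of $|Q_t|$ translates of $f$. We call $B$ \emph{regular} if
\[
s_f(\phi)\ge\eta\quad\text{and}\quad\epsilon\le s_f(\tilde\phi)\le M
\]
for all bonds $f$ with an end within distance $4\rho$ of $B$.

Among any $k$ irregular blocks there are $k'=\lceil ck\rceil$ that are more than $12\rho$ apart and violate the same one of these three inequalities. A union bound over the choice of these blocks, of the inequality, and of one offending bond for each block bounds the probability by
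\[
3\cdot2^k\Big(C\rho^d\max\{(C\eta)^c,e^{-t}\}\Big)^{k'} .
\]
This is at most $\alpha^k$ if we first take $C_1$ large and then take $\rho$ large. It remains to show that regular blocks are stiff.

Let $B$ be regular, and let $e$ be a bond, based at $x$, with an end within distance $\rho$ of $B$. Each slack in the definition of regularity is at most $M|Q_t|$. Averaging over $Q_t$ leaves affine fields unchanged, so Lemma~\ref{lem:korn}(i) gives $|\tilde\phi-\phi|\le t^C$ on $B^+$. Take $r'$ and $\kappa$ from Assumption~\ref{ass}(ii), and for $\lambda\ge1$ define
\[
\chi(y)=\frac{\big(\exp(-\operatorname{dist}(y,Q_{r'+r}(x))/\lambda)-\eta\big)_+}{1-\eta},
\qquad \phi'=\phi+\chi\,(\tilde\phi-\phi).
\]
Across a bond $f$ based at $y$, the function $\chi$ changes by at most $C(\chi(y)+\eta)/\lambda$. Hence, for the bonds that meet the support of $\chi$,
\[
s_f(\phi')\ge(1-\chi(y))\,\eta+\chi(y)\,\epsilon-Ct^C(\chi(y)+\eta)/\lambda .
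\]
The first two terms add up to at least $\epsilon(\chi(y)+\eta)/2$. So $s_f(\phi')\ge0$ when $\lambda$ is a large enough power of $t$. With this choice the support of $\chi$ has radius bounded by a power of $\log\rho$, and it lies well within $B^+$ for large $\rho$.

The bonds that meet $Q_{r'}(x)$ have $s_f(\phi')=s_f(\tilde\phi)\in[\epsilon,M]$. Assumption~\ref{ass}(ii) now provides a field $\phi''$, equal to $\phi$ outside $B^+$, with $s_e(\phi'')\le-\kappa$ and all other slacks non-negative. The segment from $\phi''$ to $\phi$ contains a point at which $s_e=0$. At this point all other bonds that meet $B^+$ have slack at least $\eta\kappa/(\kappa+M|Q_t|)$. Thus the face $\{s_e=0\}$ of $K_{B^+}$ contains a disc whose radius is bounded below in terms of $\rho$. By \eqref{eq:diam}, the volume of $K_{B^+}$ is bounded above in terms of $\rho$. Hence $p_e^{B^+}\ge p_*$ for some $p_*=p_*(\rho)>0$.
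\end{proof}

We now fix $\alpha$ with $2\cdot3^d\alpha^{1/4}\le1/2$, and treat $\rho$ and $p_*$ as constants. By \eqref{eq:tower}, every bond has
\begin{equation}\label{eq:plower}
p_e\ge(1-\alpha)p_*\ge c .
\end{equation}

\subsection{A local inequality}

A bond that does not lie in a stiff block is surrounded by a shell of stiff blocks. We show that a tangent field is nearly rigid on this shell, and then use convexity to carry that information into the region it encloses.

\begin{proposition}\label{prop:local}
There is a constant $\ell_0$ with the following property. Let $e$ be a bond based at $x$, let $\ell_0\le\ell\le L/30$, and put $\Lambda=Q_{4\ell}(x)$. There is an event $A_{e,\ell}\in\F_\Lambda$ of probability at least $1-Ce^{-c\ell}$ such that every tangent field $w$ satisfies, almost surely on $A_{e,\ell}$,
\[
\E_\Lambda(D_ew)^2\le\ell^C\,\E_\Lambda\sum_{y\in\Lambda}|\nabla w(y)|^2 .
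\]
\end{proposition}

\begin{proof}
We take $x=0$. Call a block in $Q_{2\ell}$ \emph{weak} if its conditional probability of being stiff, given $\F_\Lambda$, is less than $1/2$. Let $B_0$ be the block that contains $0$. Let $\mathcal C$ consist of $B_0$ and all blocks joined to it by a $*$-connected path of weak blocks. We define $A_{e,\ell}$ by three $\F_\Lambda$-measurable conditions:
\begin{enumerate}[label=(\alph*)]
\item $\diam K_\Lambda\le\ell^C$;
\item $\E_\Lambda s_f\ge\ell^{-C}$ for all bonds $f$ inside $Q_{2\ell}$;
\item all blocks of $\mathcal C$ lie in $Q_\ell$.
\end{enumerate}

\emph{Probability of (a) and (b).} Let $Z$ consist of $Q_{2\ell}$ and all sites joined to it by paths of bonds with slack below a small constant $\epsilon_1$. By Lemma~\ref{lem:tails} and a union bound over paths, the following holds outside an event of probability $Ce^{-c\ell}$: we have $Z\subset Q_{3\ell}$, and the bonds that meet $Q_{5\ell}$ have total slack at most $\ell^{d+1}$. Then (a) follows from \eqref{eq:diam}.

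Also, Lemma~\ref{lem:korn}(i) gives a rigid motion $R_0$ with $|\phi-R_0|\le\ell^C$ on $\Lambda$. Consider the field
\[
\phi'=\phi-\tau\,1_Z\,(\phi-R_0),\qquad 0<\tau<1 .
\]
A bond $f$ inside $Z$ has $s_f(\phi')=(1-\tau)s_f(\phi)+\tau\ge\tau$. A bond with exactly one end in $Z$ has $s_f(\phi')\ge\epsilon_1-\tau\ell^C$. So $\phi'\in K_\Lambda$ when $\tau$ is a suitable negative power of $\ell$. The barycentre $\bar\phi$ of a convex body of dimension $n_\Lambda$ has the property that $\bar\phi-(\phi'-\bar\phi)/n_\Lambda$ also lies in the body. Hence $s_f(\bar\phi)\ge s_f(\phi')/(n_\Lambda+1)$, which gives (b).

\emph{Probability of (c).} Suppose that $k$ given blocks are weak. Then, with conditional probability at least $1/3$, at least a quarter of them are not stiff. By Proposition~\ref{prop:stiff}, the $k$ blocks are therefore all weak with probability at most $3\cdot2^k\alpha^{k/4}$. If (c) fails, there is a self-avoiding $*$-path of $k=\lceil c\ell\rceil$ weak blocks that starts next to $B_0$. There are at most $3^{dk}$ such paths, so by our choice of $\alpha$ this has probability at most $Ce^{-c\ell}$.

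\emph{The inequality.} We now work on $A_{e,\ell}$, and put
\[
\bar w=\E_\Lambda w,\qquad \Gamma^2=\E_\Lambda\sum_{y\in\Lambda}|\nabla w(y)|^2 .
\]
By Lemma~\ref{lem:wall}, (a) and (b), every bond $f$ inside $Q_{2\ell}$ satisfies
\begin{equation}\label{eq:springs}
p_f^\Lambda\le\ell^C,\qquad p_f^\Lambda\,(D_f\bar w)^2\le\ell^C\Gamma^2 .
\end{equation}

Let $O$ be the union of the blocks that cannot be joined to infinity by a nearest-neighbour path of blocks avoiding $\mathcal C$. This includes the blocks of $\mathcal C$. Let $S$ be the union of the blocks outside $O$ that are $*$-adjacent to $\mathcal C$. By \ref{F:kesten}, $S$ is connected.

Suppose a block $B$ outside $O$ is $*$-adjacent to a block $B'$ in $O$. A shortest nearest-neighbour path from $B'$ to $B$ must meet $\mathcal C$, and so $B\subset S$. Hence every bond with exactly one end in $O$ has its other end in $S$.

No block of $S$ is weak. By \eqref{eq:tower}, all bonds $f$ within distance $r$ of $S$ have $p_f^\Lambda\ge p_*/2$. So \eqref{eq:springs} and Lemma~\ref{lem:korn}(i) give a rigid motion $R$ with
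\begin{equation}\label{eq:shell}
|\bar w-R|\le\ell^C\Gamma\quad\text{on }S .
\end{equation}

Let $u=1_O\,(\bar w-R)$, which we regard as a constant vector field on $K_\Lambda$. The divergence theorem gives
\[
u=\frac1{|K_\Lambda|}\int_{\partial K_\Lambda}\ip{u}{\nu}\,(\phi-\bar\phi),
\qquad\text{and so}\qquad
|u|\le\diam K_\Lambda\sum_{f\text{ meets }O}p_f^\Lambda\,|D_fu| .
\]
If $f$ is inside $O$, then $D_fu=D_f\bar w$. If $f$ has one end in $O$, then $|D_fu-D_f\bar w|\le\ell^C\Gamma$ by \eqref{eq:shell}. Multiplying the two bounds in \eqref{eq:springs} shows that $p_f^\Lambda|D_f\bar w|\le\ell^C\Gamma$. Therefore $|u|\le\ell^C\Gamma$, and \eqref{eq:shell} extends to $O\cup S$.

Both ends of $e$ lie in $O\cup S$, so $|D_e\bar w|\le\ell^C\Gamma$. By \ref{F:pw} and (a), the conditional variance of $D_ew$ is at most $\ell^C\Gamma^2$. Adding these two bounds finishes the proof.
\end{proof}

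\subsection{A Brascamp--Lieb inequality for hard constraints}

\begin{theorem}\label{thm:BL}
There are random variables $W_e\ge1$, each of whose moments is bounded uniformly in $e$ and $L$, such that every tangent field $w$ satisfies
\begin{equation}\label{eq:key}
\sum_e\E\frac{(D_ew)^2}{W_e}\le C\,\E|\nabla w|^2 .
\end{equation}
Consequently, if $H_W$ is defined by $\ip{u}{H_Wu}=\sum_e(D_eu)^2/W_e$, then
\[
\Var F\le C\,\E\ip{\nabla F}{H_W^{-1}\nabla F}\qquad\text{for all }F\in H^1(K).
\]
\end{theorem}

\begin{proof}
Let $\ell_e$ be the least power of two $\ell\in[\ell_0,L/30]$ for which $A_{e,\ell}$ occurs, and let $\ell_e=L$ if there is none. Then $\P(\ell_e>\ell)\le Ce^{-c\ell}$ for all $\ell$. Lemma~\ref{lem:wall} with $\Lambda=\T$, together with \eqref{eq:diam}, \eqref{eq:plower} and \ref{F:pw}, gives
\[
\E(D_ew)^2\le L^{C}\,\E|\nabla w|^2 .
\]
Let $C_2$ exceed both this exponent and the one in Proposition~\ref{prop:local}, and put $W_e=\ell_e^{\,C_2+d+1}$. Splitting according to the value of $\ell_e$, we find
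\[
\E\frac{(D_ew)^2}{W_e}\le\sum_{\ell}\ell^{-d-1}\sum_{y\in Q_{4\ell}(x)}\E|\nabla w(y)|^2+L^{-d-1}\,\E|\nabla w|^2 ,
\]
where $e$ is based at $x$ and $\ell$ runs over the powers of two above. Each site $y$ lies in $Q_{4\ell}(x)$ for at most $C\ell^d$ bonds, so summing over $e$ gives \eqref{eq:key}.

For the second statement, take $w$ as in \eqref{eq:HS}. By the Cauchy--Schwarz inequality and \eqref{eq:key},
\[
(\Var F)^2\le\E\ip{\nabla F}{H_W^{-1}\nabla F}\;\E\ip{w}{H_Ww}\le C\,\E\ip{\nabla F}{H_W^{-1}\nabla F}\,\Var F .\qedhere
\]
\end{proof}

\section{The covariance and the Poincar\'e constant}\label{sec:cov}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $F=\ip{u}{\phi}$, and take $w$ as in \eqref{eq:HS}. The Cauchy--Schwarz inequality and \eqref{eq:key} give
\[
\ip{\E w}{H\,\E w}=\sum_e(\E D_ew)^2\le\sum_e\E W_e\;\E\frac{(D_ew)^2}{W_e}\le C\Var F .
\]
Hence
\[
(\Var F)^2=\ip{u}{\E w}^2\le C\ip{u}{H^{-1}u}\Var F,
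\]
which is the upper bound. The lower bound is proved in Appendix~\ref{app:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $u_*\in\X$ be a plane wave of wavelength $L$ with $|u_*|=1$, and let $F_*=\ip{u_*}{\phi}$. By part (i) and Lemma~\ref{lem:korn}(ii),
\begin{equation}\label{eq:slow}
\Var F_*\ge cL^2 .
\end{equation}
This proves $C_P\ge cL^2$.

For the upper bound, write $\|g\|_p^p=L^{-d}\sum_x|g(x)|^p$ and $\hat g(k)=L^{-d}\sum_xg(x)e^{-i\ip{k}{x}}$, where $k$ runs over the frequencies of $\T$. Fix $w\in\X$, and put $g_j(x)=D_{(x,j)}w$. By Lemma~\ref{lem:korn}(ii),
\[
|\hat w(k)|\le C|k|^{-1}\sum_j|\hat g_j(k)|\qquad\text{for }k\ne0 .
\]
Let $1/p=1/2+1/(2d)$. Since $\sum_{k\ne0}|k|^{-2d}\le CL^{2d}$, the inequalities of H\"older and of Hausdorff and Young give $\|w\|_2\le CL\sum_j\|g_j\|_p$. A second use of H\"older's inequality yields
\[
|w|\le CL\,\Big(L^{-d}\sum_eW_e^d\Big)^{1/(2d)}\Big(\sum_e\frac{(D_ew)^2}{W_e}\Big)^{1/2}.
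\]

Now let $F$ be $1$-Lipschitz, and apply this bound at each $\phi$ to the field $w$ of \eqref{eq:HS}. By the Cauchy--Schwarz inequality and Theorem~\ref{thm:BL},
\[
\Var F\le\E|w|\le CL\,(\E|\nabla w|^2)^{1/2}\le CL\,(\Var F)^{1/2}.
\]
Thus $\Var F\le CL^2$, and \ref{F:milman} gives $C_P\le CL^2$.
\end{proof}

\section{Comparison of samplers}\label{sec:compare}

Theorem~\ref{thm:main}(iii) follows from part (ii) and the next proposition. For convex domains with smooth boundary this rate is due to Eberle and L\"orler \cite{EL}. Appendix~\ref{app:bps} gives a proof for polytopes.

\begin{proposition}\label{prop:bps}
On any bounded convex polytope, the BPS with specular reflection and refreshment rate $\gamma>0$ satisfies
\[
\|P_tF\|\le C\exp\Big(-\frac{ct}{\gamma^{-1}+\gamma C_P}\Big)\|F\|
\]
for all $F$ with mean zero. Here $c$ and $C$ are universal.
\end{proposition}

The function $F_*$ of \eqref{eq:slow} gives matching lower bounds.

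\begin{proposition}\label{prop:lower}
\begin{enumerate}[label=(\roman*)]
\item Let $(\phi_t,v_t)$ be a stationary process with $\phi_t\sim\pi$ and $\phi_t=\phi_0+\int_0^tv_s\,ds$, such that $\E\ip{u}{v_0}^2\le|u|^2$ for all $u\in\X$. Then the correlation of $F_*(\phi_0)$ and $F_*(\phi_t)$ is at least $1-Ct^2/L^2$.
\item A $\pi$-reversible Markov chain that updates one uniformly chosen site at each step has spectral gap at most $CL^{-d-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i) we have $\E(F_*(\phi_t)-F_*(\phi_0))^2\le t^2$, and the claim follows from \eqref{eq:slow}. In (ii), the mean square change of $F_*$ in one step is at most
\[
L^{-d}\sum_x|u_*(x)|^2\,\E(\diam K_{\{x\}})^2\le CL^{-d},
\]
by \eqref{eq:diam} and Lemma~\ref{lem:tails}(ii). Dividing by $\Var F_*$ bounds the gap.
\end{proof}

Part (i) covers the BPS, the Zig-Zag Process and the Coordinate Sampler, with any refreshment and any boundary kernel that changes only the velocity. None of them can relax in time $o(L)$, so the specular BPS attains the best possible order.

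In equilibrium the BPS makes $(2\pi)^{-1/2}\sum_ep_e|\nabla s_e|\asymp L^d$ reflections per unit time, and each reflection changes the velocity at only two sites. One relaxation time therefore involves of order $L^{d+1}$ local updates. By (ii), the Gibbs sampler needs at least order $L^{d+2}$.

\section{Discussion}

We have shown that local hard constraints confine a lattice field as strongly as springs do, and have used this to find the exact order of the relaxation time of the specular BPS. The analysis of the target and the analysis of the sampler rest on the same tangent fields. Theorem~\ref{thm:BL} may also be useful on its own, since it plays for these models the part that the Brascamp--Lieb inequality plays for uniformly convex potentials.

The results have some limitations. We use periodic boundary conditions throughout. For hard spheres the close-packing limit is taken before $L\to\infty$, so we do not prove crystalline order at any fixed density, where the configuration space is not convex. Our rate for the sampler is in $L^2$, and it does not give a sharp mixing time from a deterministic start. The constants that come from Proposition~\ref{prop:stiff} are poor.

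Several questions remain. One expects these fields to have Gaussian scaling limits, and Theorem~\ref{thm:main} shows that any such limit is non-degenerate. We expect the Zig-Zag Process, whose boundary kernel is random, to need time of order $L^2$ on the close-packed crystal, but we have proved only the lower bound of order $L$. Finally, it would be useful to know whether the covariance of a general polytope can be bounded in terms of the rates at which its faces are hit, since a PDMP sampler observes those rates as it runs.

\begin{thebibliography}{99}
\bibitem{ADNR} C.~Andrieu, A.~Durmus, N.~N\"usken and J.~Roussel. Hypocoercivity of piecewise deterministic Markov process-Monte Carlo. \emph{Ann. Appl. Probab.}, 31, 2021.
\bibitem{restricted} J.~Bierkens, A.~Bouchard-C\^ot\'e, A.~Doucet, A.~B. Duncan, P.~Fearnhead, T.~Lienart, G.~Roberts and S.~J. Vollmer. Piecewise deterministic Markov processes for scalable Monte Carlo on restricted domains. \emph{Statist. Probab. Lett.}, 136:148--154, 2018.
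\bibitem{BFR} J.~Bierkens, P.~Fearnhead and G.~Roberts. The Zig-Zag process and super-efficient sampling for Bayesian analysis of big data. \emph{Ann. Statist.}, 47:1288--1320, 2019.
\bibitem{BM} S.~Bobkov and M.~Madiman. The entropy per coordinate of a random vector is highly constrained under convexity conditions. \emph{IEEE Trans. Inform. Theory}, 57:4940--4954, 2011.
\bibitem{BVD} A.~Bouchard-C\^ot\'e, S.~J. Vollmer and A.~Doucet. The Bouncy Particle Sampler: a nonreversible rejection-free Markov chain Monte Carlo method. \emph{J. Amer. Statist. Assoc.}, 113:855--867, 2018.
\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.}, 22:366--389, 1976.
\bibitem{BLL} H.~J. Brascamp, E.~H. Lieb and J.~L. Lebowitz. The statistical mechanics of anharmonic lattices. \emph{Bull. Inst. Internat. Statist.}, 46:393--404, 1975.
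\bibitem{BW} C.~Brito and M.~Wyart. On the rigidity of a hard-sphere glass near random close packing. \emph{Europhys. Lett.}, 76:149--155, 2006.
\bibitem{CPWF} A.~Chevallier, S.~Power, A.~Wang and P.~Fearnhead. PDMP Monte Carlo methods for piecewise-smooth densities. arXiv:2111.05859, 2021.
\bibitem{CFS} I.~P. Cornfeld, S.~V. Fomin and Ya.~G. Sinai. \emph{Ergodic Theory}. Springer, 1982.
\bibitem{Dario} P.~Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. \emph{ALEA}, 21, 2024.
\bibitem{EL} A.~Eberle and F.~L\"orler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. arXiv:2412.16710, 2024.
\bibitem{Grisvard} P.~Grisvard. \emph{Elliptic Problems in Nonsmooth Domains}. Pitman, 1985.
\bibitem{Helffer} B.~Helffer. Remarks on decay of correlations and Witten Laplacians, Brascamp--Lieb inequalities and semiclassical limit. \emph{J. Funct. Anal.}, 155:571--586, 1998.
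\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.}, 74:349--409, 1994.
\bibitem{KK} S.~C. Kapfer and W.~Krauth. Sampling from a polytope and hard-disk Monte Carlo. \emph{J. Phys. Conf. Ser.}, 454:012031, 2013.
\bibitem{Kesten} H.~Kesten. Aspects of first passage percolation. In \emph{Lecture Notes in Math.} 1180. Springer, 1986.
\bibitem{Klartag} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inveniendi Analytica}, 2023.
\bibitem{LW} J.~Lu and L.~Wang. On explicit $L^2$-convergence rate estimate for piecewise deterministic Markov processes in MCMC algorithms. \emph{Ann. Appl. Probab.}, 32, 2022.
\bibitem{MaP} A.~Magazinov and R.~Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.}, 50, 2022.
\bibitem{Milman} E.~Milman. On the role of convexity in isoperimetry, spectral gap and concentration. \emph{Invent. Math.}, 177:1--43, 2009.
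\bibitem{MiP} P.~Mi{\l}o\'s and R.~Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. \emph{Comm. Math. Phys.}, 340:1--46, 2015.
\bibitem{MW} P.~Monmarch\'e and L.~Wang. On the entropic convergence for piecewise deterministic samplers: speedup and obstruction. arXiv:2606.26086, 2026.
\bibitem{PW} L.~E. Payne and H.~F. Weinberger. An optimal Poincar\'e inequality for convex domains. \emph{Arch. Rational Mech. Anal.}, 5:286--292, 1960.
\bibitem{Richthammer} T.~Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.}, 274:81--122, 2007.
\bibitem{SW} Z.~W. Salsburg and W.~W. Wood. Equation of state of classical hard spheres at high density. \emph{J. Chem. Phys.}, 37:798--804, 1962.
\bibitem{Sellke} M.~Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737, 2024.
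\bibitem{Timar} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.}, 141:475--480, 2013.
\bibitem{WR} C.~Wu and C.~P. Robert. Coordinate sampler: a non-reversible Gibbs-like MCMC sampler. \emph{Stat. Comput.}, 30:721--730, 2020.
\end{thebibliography}

\appendix

\section{Assumption~\ref{ass} for the two examples}\label{app:examples}

For large $r'$ let $\chi:\Z^d\to[0,1]$ be a cutoff that equals one on $Q_{2r}$, vanishes outside $Q_{r'}$, and is affine in $\log|x|$ in between. Across a bond based at $x$ it changes by at most $C/((1+|x|)\log r')$.

\emph{The hammock model.} The rigid motions are the constants and the slacks are at most $2$, so (i) and (iii) hold. For (ii), replace $\phi$ by $\phi-\chi\,(\phi-\phi(0))$. Since $|\phi(x)-\phi(0)|\le C|x|$, each strain is multiplied by a number in $[0,1]$ and then changed by $O(1/\log r')$. So the constraints still hold if $r'$ is large in terms of $\epsilon$. The new field is constant near $0$. Adding $\pm2/3$ at the two ends of $e$ gives $e$ strain $4/3$, and gives every other affected bond strain at most $2/3$.

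\emph{The close-packed crystal.} The triangular lattice tiles the plane by triangles. The face-centred cubic lattice tiles space by regular tetrahedra and octahedra. Each cell is infinitesimally rigid, so a field with zero strains agrees on each cell with an infinitesimal Euclidean motion. Two such motions that agree on the vertices of a common facet are equal. This proves (i). The symmetries of the lattice permute the bonds transitively, which gives (iii).

For (ii), let $\lambda=3(M+1)$ and add to $\phi$ the field $\lambda\chi(x)x$, where $x$ now denotes the position of the lattice point in $\R^d$. The slack of a bond based at $x$ increases by $\lambda\chi(x)+O(\lambda/\log r')$. So the constraints still hold for large $r'$, and near $0$ each slack increases by exactly $\lambda$. Now move the two ends of $e$ towards each other, each by $2\lambda/3$. The slack of $e$ becomes at most $M-\lambda/3=-1$. Every other affected slack decreases by at most $2\lambda/3$, and so stays positive.

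\section{The lower bound in Theorem~\ref{thm:main}(i)}\label{app:lower}

This is an argument of Mermin--Wagner type. As in \cite{Richthammer,MiP}, the deformation is modified so that clusters of nearly tight bonds move together.

The covariance and $H$ both commute with translations. By Lemma~\ref{lem:korn}(ii), it is therefore enough to show that $F=\ip{u}{\phi}$ has $\Var F\ge c|u|^2/|k|^2$ when $u$ contains only the frequencies $\pm k$. Such a field satisfies
\begin{equation}\label{eq:wave}
\sum_x|u(x+z)-u(x)|^2\le C|k|^2|z|^2|u|^2\qquad\text{for all }z .
\end{equation}

Fix a small constant $\eta>0$. For $\phi\in\X$ and sites $x\ne y$, let $\theta_{xy}$ be the minimum, over paths of bonds from $x$ to $y$, of the largest slack on the path. Put $\sigma_{xx}=1$ and
\[
\sigma_{xy}=\min\{1,(2-\theta_{xy}/\eta)_+\},\qquad
w(x)=\frac{\sum_y\sigma_{xy}u(y)}{\sum_y\sigma_{xy}} .
\]
Each $\sigma_{xy}$ is a $(C/\eta)$-Lipschitz function of $\phi$. If a bond with ends $x,x'$ has slack at most $\eta$, then $\sigma_{xy}=\sigma_{x'y}$ for all $y$, and so $w(x)=w(x')$.

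Let $\mathcal C_x=\{y:\sigma_{xy}>0\}$. By Lemma~\ref{lem:tails}(i) and a count of spanning trees, $\P(|\mathcal C_x|>i)\le(C\eta^c)^i$ for $i\ge1$. Almost everywhere,
\[
|w(x)-u(x)|\le\max_{y\in\mathcal C_x}|u(y)-u(x)|,\qquad
|\nabla w(x)|\le\frac C\eta\,|\mathcal C_x|\max_{y\in\mathcal C_x}|u(y)-u(x)| .
\]
We square these bounds, replace each maximum by a sum, take expectations and use \eqref{eq:wave}. If $\eta$ is small enough, we obtain
\[
\E|w-u|^2\le|u|^2/4,\qquad \E|\nabla w|^2\le C|k|^2|u|^2 .
\]
These bounds, and the equality of $w$ across nearly tight bonds, are preserved when we project $w$ onto $\X$, which we now do.

For small $|t|$, the map $\Psi_t(\phi)=\phi+tw(\phi)$ is a bi-Lipschitz bijection of $\X$. It leaves unchanged every slack that is at most $\eta$, and keeps the others positive. So it maps $K$ onto $K$, and
\[
\E\big[G(\Psi_t\phi)\det(I+t\nabla w)\big]=\E G
\]
for every bounded function $G$ on $K$. We expand this in powers of $t$. Taking $G=1$ gives $\E\dv w=0$ and $\E(\dv w)^2=\E\operatorname{tr}((\nabla w)^2)\le\E|\nabla w|^2$. Taking $G=F$ gives $\ip{u}{\E w}=-\E[F\dv w]$. Therefore
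\[
|u|^4/4\le\ip{u}{\E w}^2\le C|k|^2|u|^2\Var F,
\]
as required.

\section{Bouncy Particle Sampler: proof of Proposition~\ref{prop:bps}}\label{app:bps}

The billiard flow $\Phi_t$ in a polytope is defined almost everywhere for all times, and it preserves $\pi\otimes\mathcal N$ \cite[Chapter 6]{CFS}. In this appendix expectations are taken under that measure. Let $F$ be a function of the position with mean zero, and put
\[
T=1/\gamma,\qquad a(t)=\|F\circ\Phi_t-F\|,\qquad \omega=\sup_{0\le t\le T}a(t).
\]
The function $a$ is even and subadditive.

\emph{A lower bound on $\omega$.} Take $w=\nabla\psi$ as in \ref{F:neumann}, and let $g=\ip{v}{w}$ and $G=\ip{v}{\nabla w\,v}$. Integrating over the Gaussian velocity gives
\[
\E[FG]=-\|F\|^2,\qquad \|G\|^2\le3\|F\|^2,\qquad \|g\|^2\le C_P\|F\|^2 .
\]
We claim that $g\circ\Phi_T-g=\int_0^TG\circ\Phi_t\,dt$ almost everywhere. For a smooth field $w$ this holds up to the jumps of $g$ at reflections. By the formula for the flux through the boundary, their expected total size is $T|K|^{-1}\int_{\partial K}|\ip{w}{\nu}|$. This tends to zero along smooth approximations in $H^1$ of a tangent field, which proves the claim.

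Multiplying by $F/T$ and using the invariance of the measure, we get
\[
\|F\|^2\le\omega\,(\|G\|+\|g\|/T),\qquad\text{and so}\qquad
\omega^2\ge\frac{c\,\|F\|^2}{1+\gamma^2C_P}.
\]

\emph{Contraction during one flight.} Let $M_tF$ be the average of $F\circ\Phi_t$ over the velocity. Reversing the velocity turns $F\circ\Phi_t$ into $F\circ\Phi_{-t}$ and does not change $M_tF$. Hence
\[
a(2t)^2=\|F\circ\Phi_t-F\circ\Phi_{-t}\|^2\le4\big(\|F\|^2-\|M_tF\|^2\big).
\]
Let $S\ge T$. For $t\le T$, we average the inequality $a(t)\le a(t')+a(t'-t)$ over $t'\in[0,2S]$. This shows that $\omega$ is at most three times the average of $a$ over $[0,2S]$. Combining the last three bounds,
\begin{equation}\label{eq:flight}
\frac1S\int_0^S\|M_tF\|^2\,dt\le(1-\lambda)\|F\|^2,\qquad \lambda=\frac{c}{1+\gamma^2C_P}.
\end{equation}

\emph{Iteration.} Let $T_1<T_2<\cdots$ be the refreshment times. Given these times, the transition operator up to time $t$ is a product of contractions that preserve the mean. Condition only on $T_2,T_4,\dots$, so that the remaining times are independent. If $k\ge1$ and $T_{2k+2}\le t$, the interval $[T_{2k},T_{2k+2}]$ contributes a factor $M_{S-U}M_U$. Here $S$ is the length of the interval and $U$ is uniform on $[0,S]$. The function on which this factor acts depends only on later times.

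Let $N_t$ be the number of these intervals with $S\ge T$. By \eqref{eq:flight} and Jensen's inequality, every function $F$ of position and velocity with mean zero satisfies
\[
\|P_tF\|^2\le\E(1-\lambda)^{N_t}\,\|F\|^2 .
\]
The lengths of the intervals are independent Gamma variables with mean $2T$, so Chernoff's bound gives $\P(N_t<c\gamma t)\le Ce^{-c\gamma t}$. Thus $\|P_tF\|^2\le Ce^{-c\lambda\gamma t}\|F\|^2$, which proves the proposition. \qed

\end{document}
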